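\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\g}{\mathfrak g}
\newcommand{\s}{\sigma}
\newcommand{\w}{\omega}
\newcommand{\T}{\mathcal T}
\newcommand{\cC}{\mathcal C}
\newcommand{\bt}{\mathbf t}
\newcommand{\ot}{\otimes}
\newcommand{\Res}{\operatorname*{Res}}
\newcommand{\note}{\medskip\noindent{\bf Note:} }

\title{Folding of Quantum Affine Algebras\\
and the Twisted Solutions of the Yang-Baxter Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We express the R-matrix of any two finite-dimensional irreducible modules of any twisted quantum affine algebra through R-matrices of the untwisted algebra. Its spectral decomposition and its denominator factorize into untwisted ones. Behind this lies an explicit monoidal equivalence between the category of all finite-dimensional twisted modules and a category of untwisted modules.
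\end{abstract}

\section{Introduction}

Exactly solvable lattice models and factorized scattering theories are built from solutions of the Yang-Baxter equation
\begin{equation}\label{YB}
R^{12}(u)R^{13}(uv)R^{23}(v)=R^{23}(v)R^{13}(uv)R^{12}(u).
\end{equation}
A quantum affine algebra supplies an R-matrix for each pair of finite-dimensional irreducible modules, as the solution of Jimbo's linear equations \cite{Jim}. A simple Lie algebra $\g$ has an untwisted quantum affine algebra $U$. If $\g$ has a diagram automorphism $\s$ of order $\kappa>1$, it also has a twisted one, $U^\s$. Classically the twisted loop algebra sits inside the untwisted one. No such embedding is available after quantization, and twisted R-matrices have been computed separately.

The first examples belong to vector representations \cite{IK,Baz,Jim}. Delius, Gould and Zhang \cite{DGZ} found the spectral decompositions for one family of modules in each of the types $A_{2l}^{(2)}$, $A_{2l-1}^{(2)}$, $D_{l+1}^{(2)}$; see also \cite{GMW}. Their method needs tensor products without multiplicities. Dahiya and Mukhin \cite{DM} treated the first fundamental module in every twisted type, including the cases with multiplicities. Denominators for Kirillov-Reshetikhin modules were studied by Oh and Scrimshaw \cite{OS}. Cao, Fujita and Murakami \cite{CFM} determined the pole orders when one of the two modules corresponds to a cluster monomial.

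A second line of work compares the two algebras. Hernandez \cite{Her} constructed an isomorphism of Grothendieck rings by folding $q$-characters. That it preserves irreducible classes was proved in types $A$ and $D$ with $\kappa=2$ \cite{KKKO,FQ}, and in general by Negu\c t and Wang \cite{NW}, who list a functorial version among the remaining problems. Equivalences of categories are known for the core subcategories, through quiver Hecke algebras \cite{Nao}.

Here we construct a folding functor $\Phi$ on whole categories of finite-dimensional modules and prove that it is a monoidal equivalence. This gives the twisted R-matrices for all pairs of irreducible modules $M=\Phi V$, $N=\Phi W$, in all twisted types including $E_6^{(2)}$ and $D_4^{(3)}$:
\[
\begin{array}{|l|l|l|}
\hline
\text{tensor product}&\Phi V\ot\Phi W\cong\Phi(V\ot W)&\text{Theorem \ref{thmJ}}\\
\text{R-matrix}&\check R_{M,N}=c\,J^{-1}\check R_{V,W}\,J'&\text{Theorem \ref{thmR}}\\
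\text{denominator}&\prod_s d_{V,W^{\s^s}}(\w^su)&\text{Theorem \ref{thmR}}\\
\text{eigenvalues}&\prod_s\prod_\lambda\rho_\lambda^{V,W^{\s^s}}(\w^su)^{[\lambda:\nu]}&\text{Theorem \ref{thmE}}\\
\hline
\end{array}
\]
Here $\w=e^{2\pi i/\kappa}$, and $[\lambda:\nu]$ is a classical branching multiplicity. The factors $c,J,J'$ are holomorphic and invertible at the pole under consideration. On a component with multiplicity, the last line gives the determinant of the block. We assume $|q|\neq1$; see the note at the end of section \ref{secR}.

Several tools are borrowed. Gautam and Toledano Laredo \cite{GTL1,GTL2} related Yangians to quantum loop algebras by dressing currents with Cartan factors. They observed that Serre relations hold automatically on integrable modules, and they used an abelian twist to compare Drinfeld coproducts. The triangular twist between the standard and Drinfeld coproducts is due to Khoroshkin and Tolstoy \cite{KT}, and its meromorphic form is developed in \cite{GTLW}. These twists have poles exactly where tensor products become interesting. The main step of the present paper is the proof that the poles cancel in the combination which compares $U^\s$ with $U$.

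Section \ref{secU} collects the facts we need about $U^\s$. The functor is defined in section \ref{secPhi} and its tensor structure in section \ref{secJ}. Section \ref{secR} solves Jimbo's equations and works out two families in type $A$. The technical proofs are in the appendices; the cancellation of poles is in appendix \ref{appC}.

\section{Twisted quantum affine algebras}\label{secU}

Let $\g$ be simply-laced with Cartan matrix $C=(c_{ij})_{i,j\in I}$, and let $\g_0$ be the subalgebra fixed by $\s$. The index $s$ always runs over $\ZZ/\kappa$, and $c^s_{ij}=c_{\s^si,j}$. We allow $\kappa=1$, so that statements about $U^\s$ apply to $U$ too. For $U$ we write $x,\psi$ in place of $X,\Psi$. Fix $\hbar$ with $\operatorname{Re}\hbar\ne0$ and put $q^a=e^{a\hbar}$.

\subsection{Generators}

The algebra $U^\s$ is the Drinfeld-Jimbo algebra at level zero, without derivation, with $\Delta(e)=e\ot1+K\ot e$ and $\Delta(f)=f\ot K^{-1}+1\ot f$ on Chevalley generators. It has Drinfeld generators $K_i^{\pm1}$, $H_{i,n}$ $(n\neq0)$ and $X^\pm_{i,n}$. We put
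\[
X_i^\pm(z)=\sum_nX^\pm_{i,n}z^{-n},\qquad
\sum_n\Psi^\pm_{i,n}z^{-n}=K_i^{\pm1}\exp\Big(\pm\sum_{n>0}H_{i,\pm n}z^{\mp n}\Big).
\]
The Cartan generators $K_i,H_{i,n}$ commute, and with $b_{ij}=\sum_sc^s_{ij}$,
\begin{align}
&K_{\s i}=K_i,\qquad H_{\s i,n}=\w^nH_{i,n},\qquad X^\pm_{\s i,n}=\w^nX^\pm_{i,n},\label{R0}\\
&K_iX^\pm_{j,p}K_i^{-1}=q^{\pm b_{ij}}X^\pm_{j,p},\notag\\
&[H_{i,n},X^\pm_{j,p}]=\pm\frac1n\sum_s\w^{-sn}\big(q^{nc^s_{ij}}-q^{-nc^s_{ij}}\big)X^\pm_{j,n+p},\label{R1}\\
&[X^+_{i,n},X^-_{j,p}]=\sum_{s:\,\s^si=j}\w^{sp}\,\frac{\Psi^+_{i,n+p}-\Psi^-_{i,n+p}}{q-q^{-1}}.\label{R2}
\end{align}
Give $X^\pm_{i,n}$ height $\pm1$, and let $U^\s_p$ be the part of height $p$. We quote two structural results.
\begin{itemize}
\item[(P1)] \cite{Da2} These elements generate $U^\s$. Multiplication $U^-\ot U^0\ot U^+\to U^\s$ is bijective, where $U^\pm$ is generated by the $X^\pm_{i,n}$, and $U^0$ is the commutative algebra on the Cartan generators subject only to \eqref{R0}. The $K_i$ and nonzero multiples of the $X^\pm_{i,0}$ are the Chevalley generators of $U_q(\g_0)$. Multiplying each mode of index $n$ by $u^n$ is a Hopf algebra automorphism.
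\item[(P2)] (\cite[\S7.1]{Da1}; see also \cite[\S3]{Wan})
\[
\Delta(H_{i,n})\in H_{i,n}\ot1+1\ot H_{i,n}+\sum_{p>0}U^\s_{-p}\ot U^\s_p .
\]
\end{itemize}
These are proved over $\CC(q)$ and are in common use for every $q$ which is not a root of unity. A reader who wishes to rely on the original proofs alone may take $q$ transcendental.

Let $d=\kappa$ if $\s i=i$, and $d=1$ otherwise. By \eqref{R1}, the commutator with $H_{i,\pm d}$ shifts the mode of $X^+_i$, or of $X_i^-$, by $\pm d$ with a nonzero coefficient. Starting from the zero modes, (P2) therefore gives
\begin{equation}\label{lead}
\begin{split}
\Delta(X^+_{i,n})&\in X^+_{i,n}\ot1+\textstyle\sum_{p\ge0}U^\s_{-p}\ot U^\s_{p+1},\\
\Delta(X^-_{i,n})&\in 1\ot X^-_{i,n}+\textstyle\sum_{p\ge0}U^\s_{-p-1}\ot U^\s_{p}.
\end{split}
\end{equation}
The remaining defining relations of $U^\s$ will not be needed, because of the following lemma from appendix \ref{appA}.

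\begin{lemma}\label{lemA}
Let operators on a finite-dimensional space satisfy \eqref{R0}--\eqref{R2}, with commuting Cartan generators.
\begin{itemize}
\item[(a)] Let $\beta\neq0$ be a sum of simple roots of $\g_0$. An operator of weight $\pm\beta$ which commutes with all $X^\mp_{i,0}$ is zero.
\item[(b)] The operators define a representation of $U^\s$.
\end{itemize}
\end{lemma}

\subsection{Finite-dimensional modules}\label{secmod}

A \emph{module} is finite-dimensional, with $K_i=q^{h_i}$ and $h_i$ diagonalizable with integer eigenvalues. It is graded by height, using the linear combination of the $h_i$ whose commutator with every $X_j^\pm$ is $\pm X_j^\pm$. A vector is \emph{singular} if all $X^+_{i,n}$ kill it. An irreducible module has one singular line, and $U^-$ generates the module from it. We write $M_u$ for the module with currents $X_i^\pm(z/u)$.

By Cayley-Hamilton, applied to the commutator with $H_{i,d}$, the modes of $X_i^\pm$ on a module $M$ obey a linear recursion. So $z^n\mapsto X^\pm_{i,n}$ is a distribution $f\mapsto X_i^\pm[f]$ of finite support in $\CC^\times$, which can be evaluated on germs of holomorphic functions. By \eqref{R2}, the two series $\Psi_i^\pm$ are then the expansions of one rational function $\Psi_i(z)$, and \eqref{R2} becomes
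\begin{equation}\label{comm}
[X_i^+[f],X_j^-[g]]=\frac1{q-q^{-1}}\sum_{s:\,\s^si=j}\ \sum_{a\in\CC^\times}\Res_{z=a}f(z)g(\w^sz)\Psi_i(z)\frac{dz}z .
\end{equation}
In particular the poles of $\Psi_i$ lie in the support of $X_i^+$.

The joint generalized eigenspaces $M_m$ of the $\Psi_i(z)$ are labelled by tuples $m=(m_i(z))$, the \emph{loop weights}. Put
\[
y_c(z)=\frac{q^cz-1}{z-q^c},\qquad
\gamma_c(z)=\frac\hbar2\int_{-c}^c\frac{z+q^a}{z-q^a}\,da .
\]
Then $\gamma_c$ is a logarithm of $y_c$ on the sphere minus an arc of $q^{\RR}$, and
\begin{equation}\label{odd}
\gamma_c(1/z)=-\gamma_c(z),\qquad\gamma_c(\infty)=c\hbar .
\end{equation}
Let $Y_{j,b}$ be the tuple with $y_1(z/b)$ in place $j$ and $1$ elsewhere. We quote two more facts.
\begin{itemize}
\item[(P3)] (\cite{FR}, \cite[Theorem 3.2]{Her}) Each component of a loop weight is a Laurent monomial in the functions $y_1(z/b)$, $b\in\CC^\times$.
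\item[(P4)] \cite{CP,FM} Every product $m$ of tuples $Y_{j,b}$ is the highest loop weight of an irreducible $U$-module $L(m)$. If all the $b$ lie in a set $S=qS$, then the loop weights of $L(m)$ and of its two duals involve only $b\in S$.
\end{itemize}
A Laurent monomial in the $y_1(z/b)$ is determined by its zeros and poles.

A \emph{ray} is a coset of $q^\RR$ in $\CC^\times$. The rays $\w^sq^\RR$ are distinct because $|q|\ne1$. Let $\Sigma(M)$ be the union of the rays which contain a zero or pole of a loop weight of $M$. By \eqref{R1}, the part of $X_j^\pm$ supported at $a$ maps $M_m$ to $M_{mA_{j,a}^{\pm1}}$, where
\[
(A_{j,a})_i(z)=\prod_sy_{c^s_{ij}}(\w^sz/a).
\]
If this part is nonzero, then $q^2a$ is a zero or pole of a loop weight. Hence all supports, and all poles of $\Psi_i^{\pm1}$, lie in $\Sigma(M)$. By (P2), the loop weights of $M\ot N$ are the products of those of $M$ and $N$.

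If $m_i=\prod_by_1(z/b)^{e_b}$, we define on $M_m$
\[
\Lambda_i(z)=\sum_be_b\gamma_1(z/b)+\log\big(\Psi_i(z)/m_i(z)\big),
\]
the last logarithm being that of a unipotent operator. This logarithm of $\Psi_i$ is holomorphic on the sphere outside finitely many compact arcs in $\Sigma(M)$. Its expansions at $\infty$ and $0$ are $\pm(\hbar h_i+\sum_{n>0}H_{i,\pm n}z^{\mp n})$. By analytic continuation from $\infty$, relation \eqref{R1} gives
\begin{equation}\label{logrel}
[\Lambda_i(z),X_j^\pm(w)]=\pm\sum_s\gamma_{c^s_{ij}}(\w^sz/w)\,X_j^\pm(w).
\end{equation}
Conversely, the expansions of \eqref{logrel} give back \eqref{R1}.

\section{Folding of representations}\label{secPhi}

Call a $U$-module $V$ \emph{admissible} if the sets $\w^s\Sigma(V)$ are disjoint. Then
\[
\lambda_i(z)=\sum_{s\ne0}\Lambda_{\s^si}(\w^sz)
\]
is holomorphic near $\Sigma(V)$. We define the distributions $\xi_i^\pm(z)=e^{\lambda_i(z)/2}x_i^\pm(z)$ and put
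\begin{equation}\label{fold}
X_i^\pm(z)=\sum_s\xi^\pm_{\s^si}(\w^sz),\qquad
\Psi_i(z)=\prod_s\psi_{\s^si}(\w^sz).
\end{equation}
Fix a union of rays $\Sigma$ such that $\CC^\times$ is the disjoint union of the $\w^s\Sigma$. Let $\cC_\Sigma$ be the monoidal category of $U$-modules with $\Sigma(V)\subset\Sigma$, and let $\cC^\s$ be the category of all $U^\s$-modules.

\begin{theorem}\label{thmPhi}
For admissible $V$, the formulas \eqref{fold} define a $U^\s$-module $\Phi V$ on the space $V$. The functor $\Phi:\cC_\Sigma\to\cC^\s$ is an isomorphism of categories.
\end{theorem}

\begin{proof}
Relation \eqref{R0} holds by construction. The function $\Psi_i$ has the logarithm $\Lambda_i+\lambda_i$, and \eqref{logrel} for $U^\s$ follows by summing \eqref{logrel} for $U$.

For \eqref{comm}, note that $[\lambda_i(z),x_j^\pm(w)]=\pm\phi_{ij}(z/w)x_j^\pm(w)$ with
$\phi_{ij}(z)=\sum_{s\ne0}\gamma_{c^s_{ij}}(\w^sz)$. Since $c^s_{ji}=c^{-s}_{ij}$, equation \eqref{odd} gives $\phi_{ji}(1/z)=-\phi_{ij}(z)$. In particular $\phi_{ii}(1)=0$. Moving the exponentials to the left produces the same factor in both orders of the product:
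\begin{equation}\label{dress}
[\xi_i^+(z),\xi_j^-(w)]=e^{(\lambda_i(z)+\lambda_j(w)+\phi_{ij}(z/w))/2}\,[x_i^+(z),x_j^-(w)].
\end{equation}
As $e^{\lambda_i}\psi_i=\Psi_i$, this says that
\begin{equation}\label{xicomm}
[\xi_i^+[f],\xi_j^-[g]]=\frac{\delta_{ij}}{q-q^{-1}}\sum_{a\in\Sigma(V)}\Res_{z=a}f(z)g(z)\Psi_i(z)\frac{dz}z .
\end{equation}
Summing over the translates in \eqref{fold} gives \eqref{comm}. By Lemma \ref{lemA}, $\Phi V$ is a module.

Now let $M$ be a $U^\s$-module, with logarithms $\Lambda^M_i$. By Cauchy's formula, $\Lambda_i^M$ is a sum of functions, one for each ray of $\Sigma(M)$, each holomorphic outside a compact arc in its ray. This decomposition is unique if each summand is required to take opposite values at $0$ and $\infty$. Let $\Lambda_i$ be the sum of the terms belonging to rays in $\Sigma$. Uniqueness and \eqref{R0} give $\Lambda^M_i=\Lambda_i+\lambda_i$, with $\lambda_i$ as above.

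The function $\psi_i=e^{\Lambda_i}=\Psi_ie^{-\lambda_i}$ is holomorphic outside $\Sigma$ and meromorphic near it. So it is rational, and $\psi_i(0)\psi_i(\infty)=1$. Let $\xi_j^\pm$ be the part of $X_j^\pm$ supported in $\Sigma$. In \eqref{logrel} for $\xi_j^\pm$, each term on the right takes opposite values at $z=0,\infty$, and only the term $s=0$ is singular in $\Sigma$. Uniqueness of the decomposition therefore gives
\[
[\Lambda_i(z),\xi_j^\pm(w)]=\pm\gamma_{c_{ij}}(z/w)\,\xi_j^\pm(w).
\]
Put $x_i^\pm=e^{-\lambda_i/2}\xi_i^\pm$. Restricting \eqref{comm} to $\Sigma$ gives \eqref{xicomm}, and \eqref{dress} read backwards gives \eqref{comm} for $U$. By Lemma \ref{lemA} we have a representation $V$ of $U$.

The operator $\psi_i(\infty)$ is diagonalizable, as in every finite-dimensional representation of $U_q(sl_2)$ \cite[Ch.~2]{Jan}. By (P3) the eigenvalues of $\Lambda_i(\infty)$ lie in $\hbar\ZZ$. So $V$ is in $\cC_\Sigma$ and has the logarithms $\Lambda_i$. The two constructions are inverse to each other, and both preserve intertwining maps.
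\end{proof}

The functor preserves submodules, heights and singular vectors. It restricts weights from $\g$ to $\g_0$, and it folds loop weights by the second formula in \eqref{fold}. This recovers, for our $q$, the theorem of \cite{NW} on finite-dimensional modules.

Let $W^\s$ be the module with currents $x^\pm_{\s i}(z)$, and let $W^{[s]}=(W^{\s^s})_{\w^{-s}}$, which has currents $x^\pm_{\s^si}(\w^sz)$. From \eqref{fold},
\begin{equation}\label{equiv}
\Phi(V_u)=(\Phi V)_u,\qquad\Phi(W^{[s]})=\Phi W .
\end{equation}

\section{Tensor products}\label{secJ}

Call $M$ and $N$ \emph{separated} if $\Sigma(M)\cap\Sigma(N)=\emptyset$. An operator on $M\ot N$ is \emph{diagonal} if it preserves both heights. Let $\T$ be the nilpotent algebra spanned by the operators which lower the first height and raise the second by the same positive amount.

\begin{proposition}\label{propF}
For separated $U^\s$-modules there is a unique $F=F_{M,N}\in1+\T$ with $F\Delta(\Psi_i(z))F^{-1}=\Psi_i(z)\ot\Psi_i(z)$. It satisfies
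\begin{equation}\label{Drin}
\begin{split}
F\Delta(X_i^+(z))F^{-1}&=X_i^+(z)\ot1+\Psi_i(z)\ot X_i^+(z),\\
F\Delta(X_i^-(z))F^{-1}&=X_i^-(z)\ot\Psi_i(z)+1\ot X_i^-(z),
\end{split}
\end{equation}
and it fixes $v\ot w$ whenever $w$ is singular.
\end{proposition}

\begin{proof}
By separation, a product $mn$ of loop weights determines $m$ and $n$. So every operator commuting with the $\Psi_i\ot\Psi_i$ preserves the spaces $M_m\ot N_n$ and is diagonal. This proves uniqueness.

The projector $\Pi_{mn}$ onto $(M\ot N)_{mn}$ is a polynomial in the Cartan generators. By (P2) it is congruent modulo $\T$ to the projector $P_m\ot P_n$ onto $M_m\ot N_n$. Put
\begin{equation}\label{Fdef}
F=\sum_{m,n}(P_m\ot P_n)\,\Pi_{mn}\in1+\T .
\end{equation}
Then $F\Delta(\Psi_i)F^{-1}$ lies in $\Psi_i\ot\Psi_i+\T$ and commutes with all $P_m\ot P_n$, so it equals $\Psi_i\ot\Psi_i$. Elements of positive height kill singular vectors by (P1). Hence $\Pi_{mn}=P_m\ot P_n$ on the vectors $v\ot w$ with $w$ singular, and $F$ fixes them.

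Write $\hat X_i^\pm$ for the left sides of \eqref{Drin}. Their part at a point $a$ multiplies loop weights by $A_{i,a}^{\pm1}$. If $a\in\Sigma(M)$ this can change only $m$, and if $a\in\Sigma(N)$ only $n$. Comparison with \eqref{lead} shows that $\hat X_i^+=X_i^+\ot1$ on $\Sigma(M)$, and $\hat X_i^-=1\ot X_i^-$ on $\Sigma(N)$.

For a germ $g$ along $\Sigma(M)$ put $D=\hat X_j^-[g]-(X_j^-\ot\Psi_j)[g]$. The operator $X^+_{i,0}\ot1$ is $\hat X_i^+$ evaluated on the indicator function of $\Sigma(M)$. Apply \eqref{comm} in $M\ot N$ and in $M$, using $\Psi_{\s^si}(\w^sz)=\Psi_i(z)$. The two terms of $D$ then have the same commutator with $X^+_{i,0}\ot1$. For the action on the first factor, $D$ has weight minus a simple root, so $D=0$ by Lemma \ref{lemA}(a). The same argument with $1\ot X^-_{i,0}$ identifies $\hat X_j^+$ on $\Sigma(N)$.
\end{proof}

We write $M\ot_DN$ for the module defined by the right sides of \eqref{Drin}. The second ingredient is the logarithm of the abelian R-matrix, constructed in appendix \ref{appB}.

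\begin{proposition}\label{propO}
For separated $U$-modules there is an operator $\Omega_{V,W}$ on $V\ot W$, bilinear in the logarithms $\Lambda_i$ of $V$ and of $W$, such that
\begin{equation}\label{Om}
\begin{split}
[\Omega_{V,W},x_j^\pm(w)\ot1]&=\pm\,x_j^\pm(w)\ot\Lambda_j(w),\\
[\Omega_{V,W},1\ot x_j^\pm(w)]&=\mp\,\Lambda_j(w)\ot x_j^\pm(w).
\end{split}
\end{equation}
\end{proposition}

Suppose that $V\oplus W$ is admissible, and put $\Theta_{V,W}=\sum_{s\ne0}\Omega_{V,W^{[s]}}$. This operator commutes with the Cartan generators of both factors. It satisfies \eqref{Om} with $\lambda_j$ in place of $\Lambda_j$, for $x_j^\pm$ and hence also for $\xi_j^\pm$.

If $V$ and $W$ are moreover separated, conjugation by $e^{\Theta/2}$ acts as follows:
\begin{align*}
\xi_j^+\ot1+\Psi_j\ot\xi_j^+&\ \mapsto\ (e^{\lambda_j/2}\ot e^{\lambda_j/2})(x_j^+\ot1+\psi_j\ot x_j^+),\\
\xi_j^-\ot\Psi_j+1\ot\xi_j^-&\ \mapsto\ (e^{\lambda_j/2}\ot e^{\lambda_j/2})(x_j^-\ot\psi_j+1\ot x_j^-).
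\end{align*}
On the left are the currents of $\Phi V\ot_D\Phi W$ restricted to $\Sigma(V\oplus W)$, and on the right those of $\Phi(V\ot_DW)$. By \eqref{R0} these restrictions determine the currents. Therefore
\begin{equation}\label{J}
J_{V,W}=F_{V,W}^{-1}\;e^{\Theta_{V,W}/2}\;F_{\Phi V,\Phi W}\ :\ \Phi V\ot\Phi W\longrightarrow\Phi(V\ot W)
\end{equation}
is an isomorphism of $U^\s$-modules. It lies in $e^{\Theta/2}+\T$. It is natural in $V$ and $W$, and is unchanged by a common shift of the spectral parameter.

When the rays of $V$ and $W$ collide, each of the two factors $F$ can have poles. We prove in appendix \ref{appC} that the product has none.

\begin{theorem}\label{thmJ}
For all $V,W$ in $\cC_\Sigma$, the function $u\mapsto J_{V_u,W}$ extends holomorphically to $u=1$. Its value $J_{V,W}$ there is a natural isomorphism $\Phi V\ot\Phi W\to\Phi(V\ot W)$, and
\begin{equation}\label{cocycle}
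J_{V\ot V',V''}\,(J_{V,V'}\ot1)=J_{V,V'\ot V''}\,(1\ot J_{V',V''}).
\end{equation}
Thus $\Phi:\cC_\Sigma\to\cC^\s$ is an equivalence of monoidal categories.
\end{theorem}

No irreducibility is assumed here. Corresponding tensor products, with any number of factors, have the same lattices of submodules and the same spaces of intertwiners.

\section{Solutions to Jimbo's equations}\label{secR}

For irreducible modules $M,N$, Jimbo's equations ask for an intertwiner
\[
\check R_{M,N}(u):M_u\ot N\to N\ot M_u .
\]
We normalize it to send the product of the singular vectors to their product in the opposite order. It is a rational function of $u$, and $P\check R$ solves \eqref{YB}, where $P$ is the flip \cite{Jim,CP}. Let $d_{M,N}(u)$ be the polynomial whose zeros are the poles of $\check R_{M,N}$ in $\CC^\times$, with their orders. The sign $\doteq$ means equality up to a nonzero constant.

Throughout this section $V,W$ are irreducible and admissible, and $M=\Phi V$, $N=\Phi W$. By Theorem \ref{thmPhi} this covers every pair of irreducible $U^\s$-modules.

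\subsection{R-matrices and their poles}

For separated $V_u,W$ put $E_{V,W}(u)=P\,F_{W,V_u}\check R_{V,W}(u)F_{V_u,W}^{-1}$.

\begin{theorem}\label{thmR}
\begin{itemize}
\item[(a)] If $M_u$ and $N$ are separated, then $\check R_{M,N}$ has no pole at $u$, and
\begin{equation}\label{Rform}
\check R_{M,N}(u)=F_{N,M_u}^{-1}\;P\,\prod_sE_{V,W^{\s^s}}(\w^su)\;F_{M_u,N}.
\end{equation}
\item[(b)] Given $M,N$ and $u_0\in\CC^\times$, one can choose $V,W$ with $V_{u_0}\oplus W$ admissible. For any such choice and $u$ near $u_0$,
\[
\check R_{M,N}(u)=c(u)\,J_{W,V_u}^{-1}\,\check R_{V,W}(u)\,J_{V_u,W},
\]
where the scalar $c$ and both operators $J$ are holomorphic and invertible at $u_0$. In particular the two R-matrices have the same elementary divisors at $u_0$.
\item[(c)] If $\Sigma(V)$ and $\Sigma(W)$ are contained in $q^\RR$, then
\[
d_{M,N}(u)\doteq\prod_sd_{V,W^{\s^s}}(\w^su).
\]
\end{itemize}
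\end{theorem}

\begin{proof}
(a) Let $v,w$ be the singular vectors. In $M_u\ot_DN$, the parts of the $X_i^-$ on $\Sigma(M_u)$ generate $M\ot w$ from $v\ot w$. The parts on $\Sigma(N)$ then generate everything. So the normalized intertwiner is unique.

Put $\Xi=\sum_s\Omega_{V_u,W^{[s]}}$. By \eqref{Om} and \eqref{fold}, $\Xi$ satisfies \eqref{Om} with the currents and logarithms of $M_u$ and $N$. Hence $Pe^\Xi$ intertwines $M_u\ot_DN$ with $N\ot_DM_u$. It follows that $\check R_{M,N}(u)$ is $F_{N,M_u}^{-1}Pe^\Xi F_{M_u,N}$ divided by the eigenvalue of $e^\Xi$ on $v\ot w$. This expression is holomorphic in $u$ (see \ref{appC1}).

The case $\kappa=1$ shows that $E_{V,W}(u)$ is $e^{\Omega_{V_u,W}}$, normalized in the same way. Since $E_{V,W^{[s]}}(u)=E_{V,W^{\s^s}}(\w^su)$, we obtain \eqref{Rform}.

(b) For the choice, apply Theorem \ref{thmPhi} to $M_{u_0}$ and $N$. If $V_{u_0}\oplus W$ is admissible, it lies in $\cC_\Sigma$ for some $\Sigma$. By Theorem \ref{thmJ}, $J_{V_u,W}$ and $J_{W,V_u}=J_{W_{1/u},V}$ are holomorphic and invertible at $u_0$. They preserve the top lines and act on them by holomorphic nonvanishing scalars. Let $c$ be the ratio of these scalars which normalizes the right side. That side is then an intertwiner, and the uniqueness in (a) applies for generic $u$.

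(c) By (a), all poles lie on the rays $\w^{-s}q^\RR$. If $u_0\in\w^{-s}q^\RR$, then $V_{u_0}\oplus W^{[s]}$ has at most one ray and is admissible. By (b) and \eqref{equiv}, the pole order at $u_0$ is that of $\check R_{V,W^{\s^s}}(\w^su)$. The other factors are regular at $u_0$, by (a) for $\kappa=1$.
\end{proof}

\subsection{Eigenvalues}

The R-matrix commutes with $U_q(\g_0)$, whose action does not depend on $u$. So it maps the multiplicity space of the irreducible module $V_0(\nu)$ in $M\ot N$ to the one in $N\ot M$. Let $\rho^{M,N}_\nu(u)$ be the determinant of this map in fixed bases. If the multiplicity is one, this is the coefficient of $V_0(\nu)$ in the spectral decomposition.

Define $\rho^{V,W}_\lambda(u)$ in the same way for $U_q(\g)$, and set $\rho=1$ for components which do not occur. Let $[\lambda:\nu]$ be the multiplicity of $V_0(\nu)$ in the restriction of the $\g$-module $V(\lambda)$ to $\g_0$.

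\begin{theorem}\label{thmE}
For every dominant weight $\nu$ of $\g_0$,
\[
\rho_\nu^{M,N}(u)\doteq\prod_s\prod_\lambda\rho_\lambda^{V,W^{\s^s}}(\w^su)^{[\lambda:\nu]} .
\]
\end{theorem}

\begin{proof}
Let $\mu$ be a weight of $\g_0$. The $\mu$-weight space of $M\ot N$ is also, for each $s$, the sum of those weight spaces of $V\ot W^{\s^s}$ whose weights restrict to $\mu$. The operators $F$ preserve it and are unipotent. So \eqref{Rform} and the definition of $E$ give
\[
\det\big(P\check R_{M,N}(u)|_\mu\big)=\prod_s\det\big(P\check R_{V,W^{\s^s}}(\w^su)|_\mu\big).
\]
Let $\tilde\rho_\nu$ be the right side of the theorem. Decomposing both sides of the last equation into isotypic components gives
\[
\prod_\nu(\rho^{M,N}_\nu)^{\dim V_0(\nu)_\mu}\doteq\prod_\nu\tilde\rho_\nu^{\;\dim V_0(\nu)_\mu}.
\]
The matrix $\dim V_0(\nu)_\mu$, with $\nu,\mu$ dominant, is unitriangular. The claim follows by downward induction on $\nu$.
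\end{proof}

\note The untwisted factors can be read off from $q$-characters, as in \cite{FR}. Let $m^+,n^+$ be the highest loop weights, and write $m=m^+\prod A_{i,a}^{-1}$ and $n=n^+\prod A_{j,b}^{-1}$. Applying \eqref{Om} to one lowering current at a time, first in $W$ and then in $V$, shows that $E_{V,W}(u)$ has on $V_m\ot W_n$ the single eigenvalue
\[
\prod_{(j,b)}m_j^+(b/u)\prod_{(i,a)}n_i(ua)^{-1}.
\]
These eigenvalues give the determinants on weight spaces, and hence all $\rho_\lambda^{V,W}$.

\subsection{R-matrices for $U_q(A_{n-1}^{(2)})$}

Let $\g=sl(n)$, $\lambda_j=\epsilon_1+\dots+\epsilon_j$ and $\langle a\rangle_\pm=(u\pm q^a)/(1\pm uq^a)$. The substitution $u\to-u$ exchanges $\langle a\rangle_+$ and $\langle a\rangle_-$ up to sign. The untwisted eigenvalues below are given by the tensor product graph method \cite{DGZ94}. The coproduct of \cite{DGZ} is opposite to ours, so the spectral parameter there is our $u^{-1}$.

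\emph{Exterior powers.} Let $n=2l+1$, $V=L(Y_{k,1})$ and $W=L(Y_{r,1})$ with $k\le r\le l$. Then $W^\s=L(Y_{n-r,1})$. For $r'=r$ or $n-r$, the product $V\ot L(Y_{r',1})$ has the summands $V(\lambda_a+\lambda_{k+r'-a})$, $0\le a\le k$, with eigenvalues $\prod_{i=a}^{k-1}\langle k+r'-2i\rangle_-$.

By the branching rule in \cite[App.~B]{DGZ}, the $so(n)$-components are labelled by $0\le c\le a\le k$. Their highest weights are $\lambda_c+\lambda_d$, where $d$ is the smaller of $k+r-2a+c$ and $n-(k+r-2a+c)$. Such a component lies in the summand $a$ for $r'=r$, and in the summand $k-a+c$ for $r'=n-r$. Theorem \ref{thmE} gives
\[
\rho_{\lambda_c+\lambda_d}\doteq\prod_{i=a}^{k-1}\langle k+r-2i\rangle_-\prod_{j=1}^{a-c}\langle n-r-k+2j\rangle_+ .
\]
This is the formula obtained in \cite{DGZ} for $k+r\le l$. Each of its two products is an untwisted eigenvalue.

\emph{Symmetric powers.} Let $V=L(\prod_{i=1}^kY_{1,q^{k+1-2i}})$, and let $W$ be the same with $r\ge k$ in place of $k$. For $0\le j\le k$, the summands of $V\ot W$ and $V\ot W^\s$ have highest weights
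\[
\alpha_j=(k+r-2j)\lambda_1+j\lambda_2,\qquad
\beta_j=(k-j)\lambda_1+(r-j)\lambda_{n-1}.
\]
Their eigenvalues are $\prod_{i=1}^j\langle k+r+2-2i\rangle_-$ and $\prod_{i=1}^j\langle n+k+r-2i\rangle_-$ respectively. Hence
\[
\rho_\nu\doteq\prod_{j=1}^k\prod_{i=1}^j\langle k+r+2-2i\rangle_-^{[\alpha_j:\nu]}\;\langle n+k+r-2i\rangle_+^{[\beta_j:\nu]} .
\]
For even $n$ this is the second family of \cite{DGZ}. For odd $n$ multiplicities occur, and the same formula gives the determinant of every block.

\note An automorphism of the field $\CC$ moves any transcendental $q$ off the unit circle. The algebraic conclusions therefore hold for such $q$ as well. These include the monoidal equivalence, Theorem \ref{thmR}(c) and Theorem \ref{thmE} for the modules whose loop weights involve only $b\in q^\ZZ$. Our proof does not cover algebraic $q$ all of whose conjugates have modulus one.

\appendix

\section{Note on the defining relations}\label{appA}

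We prove Lemma \ref{lemA}.

(a) Let $T$ have weight $\beta$ and commute with all $X^-_{i,0}$. The form $(b_{ij})$ is positive definite on the root lattice of $\g_0$. So there is an $i$ with $K_iTK_i^{-1}=q^pT$ and $p>0$.

The operators $K_i,X^\pm_{i,0}$ represent $U_{q_i}(sl_2)$, where $q_i=q^{b_{ii}/2}$. In the adjoint action on operators, $f$ sends $T$ to a multiple of $[X^-_{i,0},T]K_i=0$. A lowest weight vector of a finite-dimensional representation has $K_i$-eigenvalue $\pm q_i^{-n}$ with $n\ge0$ \cite[Ch.~2]{Jan}. Hence $T=0$. The case of weight $-\beta$ follows by the Chevalley involution of $U_{q_i}(sl_2)$.

(b) Let $\tilde U$ be defined by the stated relations, with subalgebras $\tilde U^\pm,\tilde U^0$. The relations give $\tilde U=\tilde U^-\tilde U^0\tilde U^+$. By (P1), $\tilde U^0=U^0$, and the kernel of $\tilde U\to U^\s$ is generated by the kernels $\mathcal K^\pm$ of $\tilde U^\pm\to U^\pm$. These are graded by weight and vanish in weight zero.

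We show by induction on the height that a homogeneous $a\in\mathcal K^+$ acts as zero. Write $[a,X^-_{i,0}]=\sum_pg_pa_p$, with $g_p\in U^0$ linearly independent and $a_p\in\tilde U^+$ of smaller height. The left side vanishes in $U^\s$, so $a_p\in\mathcal K^+$ by (P1). By induction $a$ acts by an operator commuting with all $X^-_{i,0}$. This operator is zero by (a). The proof for $\mathcal K^-$ is the same.

\section{The abelian factor}\label{appB}

We prove Proposition \ref{propO}, adapting the construction of \cite{GTL2}. Put
\[
B(n)=(q^{nc_{ij}}-q^{-nc_{ij}})_{i,j}=(q^n-q^{-n})(q^n+q^{-n}-2+C).
\]
Let $\mathsf q$ be whichever of $q^{\pm1}$ has modulus greater than one. For $n\geq1$ we have $B(n)^{-1}=\sum_{p\ge1}B_p\,\mathsf q^{-np}$, with matrices $B_p$ independent of $n$. They grow at most polynomially in $p$, because the eigenvalues of $2-C$ lie in $(-2,2)$. Define
\begin{multline}\label{Odef}
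\Omega_{V,W}=\hbar\sum_{i,j}(C^{-1})_{ij}\,h_i\ot h_j\\
+\sum_{i,j,p}(B_p)_{ij}\oint\frac{dz}{2\pi\mathrm i}\;\Lambda_i'(z)\ot\big(\Lambda_j(\mathsf q^pz)-\hbar h_j\big).
\end{multline}
The contour surrounds the poles of the rational function $\Lambda_i'$ of $V$. It lies, with its interior, in a union of rays disjoint from $\Sigma(W)$. The last bracket is $O(|\mathsf q|^{-p})$, so the sum converges.

Replace $V$ by $V_t$. Both sides of \eqref{Om} are holomorphic for $t$ in a connected neighbourhood of $q^\RR$. It is thus enough to check \eqref{Om} for large $|t|$.

There we expand $\Lambda_j$ of $W$ at infinity. The residue at $z=0$ gives $\oint z^{-n}\Lambda_i'(z)\,dz/2\pi\mathrm i=nH_{i,-n}$. So the second line of \eqref{Odef} becomes
\[
\sum_{n>0}\sum_{i,j}n\,(B(n)^{-1})_{ij}\,H_{i,-n}\ot H_{j,n}.
\]
By \eqref{R1}, the commutators of $\Omega$ with $x_j^\pm(w)\ot1$ and $1\ot x_j^\pm(w)$ are
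\[
\pm\,x_j^\pm(w)\ot\Big(\hbar h_j+\sum_{n>0}H_{j,n}w^{-n}\Big),\qquad
\pm\Big(\hbar h_j+\sum_{n>0}H_{j,-n}w^{n}\Big)\ot x_j^\pm(w).
\]
For large $|t|$ these series converge on the supports of the currents, to $\Lambda_j(w)$ and $-\Lambda_j(w)$ respectively. This proves \eqref{Om}.

\section{Cancellation of the poles}\label{appC}

We prove Theorem \ref{thmJ}. The poles are easily seen to cancel when $W$ is generated by singular vectors. The identity \eqref{cocycle} extends this to tensor products of such modules, and we show that every module embeds in such a product.

\subsection{Dependence on parameters}\label{appC1}

A \emph{family} is a product $V(\bt)=V^1_{t_1}\ot\dots\ot V^r_{t_r}$, with $V^\alpha$ in $\cC_\Sigma$ and $\bt$ near $\mathbf 1=(1,\dots,1)$. It is admissible, because only finitely many rays are involved.

The generators act by Laurent polynomials in $\bt$. By section \ref{secmod} the currents are supported in $\bigcup_\alpha t_\alpha S$ for a fixed finite set $S$, with order bounded in terms of the dimension. So they are annihilated by a monic polynomial in $z$ whose coefficients are holomorphic in $\bt$. It follows that the $x_i^\pm[f]$ are holomorphic in $\bt$. So are $\psi_i(z)$ and $\Lambda_i(z)=\hbar h_i+\int_\infty^z\psi_i^{-1}d\psi_i$, away from their singularities. Hence the action on $\Phi V(\bt)$ is holomorphic near $\mathbf1$, and by \eqref{Odef} so is $\Theta$ for any two families.

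For families which stay separated, $F$ is the unique solution of a linear system with holomorphic coefficients. By Cramer's rule $F$ is then holomorphic, and so are $\Omega$ and $J$.

Given $W$ in $\cC_\Sigma$, call $\bt$ \emph{generic} if every $V^\alpha_{t_\alpha}$ is separated from $W$. Generic points form a dense open set. Call $W$ \emph{good} if, for every family, $J_{V(\bt),W}$ extends holomorphically from the generic points to a neighbourhood of $\mathbf1$.

By continuity such an extension is an intertwiner and lies in $e^{\Theta/2}+\T$. It is therefore invertible. Its value at $\mathbf 1$ depends only on $V(\mathbf1)$, as one sees along the line $t_1=\dots=t_r$.

\subsection{The cocycle identity for separated modules}\label{appC2}

Let $V,V',V''$ be pairwise separated, with admissible sum. Consider operators on their product which change the three heights by $p_1,p_2,p_3$ with $p_1+p_2+p_3=0$. Let $\T'$ be spanned by those with $p_3>0$ or $p_3=0>p_1$. Let $\T''$ be spanned by those with $p_1<0$ or $p_1=0<p_3$. Both are nilpotent algebras.

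By (P2) and coassociativity, the off-diagonal part of each Cartan generator lies in $\T'\cap\T''$. As in \eqref{Fdef}, the spectral projectors give an operator $F\in1+\T'\cap\T''$ which conjugates the Cartan currents of $V\ot V'\ot V''$ to $\psi_i^{\ot3}$. Let $F^\s$ be the corresponding operator for $\Phi V\ot\Phi V'\ot\Phi V''$.

The logarithms of a tensor product are $\Lambda_i\ot1+1\ot\Lambda_i$ modulo $\T$, and $\Theta$ is bilinear in the logarithms. So the left side of \eqref{cocycle} lies in $D+\T'$ and the right side in $D+\T''$, with the same
\[
D=e^{(\Theta_{12}+\Theta_{13}+\Theta_{23})/2}.
\]
If $G$ is either side, then $FG(F^\s)^{-1}$ commutes with the $\Psi_i^{\ot3}$. By separation it is diagonal, so it equals $D$. This proves \eqref{cocycle} in the separated case.

\subsection{Good modules}

\begin{lemma}\label{lemgood}
\begin{itemize}
\item[(a)] A module generated by singular vectors is good.
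\item[(b)] Submodules and tensor products of good modules are good.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Let $W^0\subset W$ be the space of singular vectors. The Cartan generators preserve it. By Proposition \ref{propF}, $J_{V(\bt),W}=e^{\Theta/2}$ on $V(\bt)\ot W^0$ for generic $\bt$.

By Theorem \ref{thmPhi}, $W^0$ generates $\Phi W$. Hence $V(\mathbf 1)\ot W^0$ generates $\Phi V(\mathbf1)\ot\Phi W$. Indeed, by the coproduct of the Chevalley generators, the vectors $w$ for which $V(\mathbf 1)\ot w$ lies in a given submodule form a submodule of $\Phi W$.

Choose $a_\alpha\in U^\s$ and $v_\alpha\in V(\mathbf 1)\ot W^0$ such that the $a_\alpha v_\alpha$ form a basis at $\bt=\mathbf1$. They remain a basis for nearby $\bt$. For generic $\bt$,
\[
J_{V(\bt),W}(a_\alpha v_\alpha)=a_\alpha\,e^{\Theta/2}v_\alpha ,
\]
where the right side is computed in $\Phi(V(\bt)\ot W)$. That side is holomorphic at $\mathbf 1$.

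(b) For submodules use naturality. Let $A$ and $B$ be good, and let $\bt$ be generic for both. Apply \ref{appC2} to $V(\bt),A_u,B$ with $u$ generic, and let $u\to1$. Since $V(\bt)$ stays separated from $A_u\ot B$, we obtain
\[
J_{V(\bt),A\ot B}=J_{V(\bt)\ot A,B}\;(J_{V(\bt),A}\ot1)\;(1\ot J_{A,B})^{-1}.
\]
The first factor on the right is the value at $u=1$ of the extension for the family $V(\bt)\ot A_u$. All three factors are holomorphic at $\bt=\mathbf1$.
\end{proof}

\begin{lemma}\label{lemL}
For every $W$ in $\cC_\Sigma$ there is an irreducible $L$ in $\cC_\Sigma$ such that $L\ot W$ is generated by singular vectors.
\end{lemma}

\begin{proof}
Let $S\subset\Sigma$ be a finite set containing the supports of the currents of $W$. Choose $e$ so that $x_i^+[f]=0$ on $W$ whenever $f$ vanishes to order $e$ on $S$.

Let $W^*$ be the dual for which $\mathrm{Hom}(L\ot W,Q)=\mathrm{Hom}(L,Q\ot W^*)$. Below, $n,n'$ denote loop weights of $W$ and $n^*$ those of $W^*$. The $A_{j,b}$ are multiplicatively independent. So there is a finite set $Z\supset S$ with this property: if $n/n'$ or $nn^*$ is a Laurent monomial in the $A_{j,b}$, then only $b\in Z$ occur in it.

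Choose $p\geq1$ with $q^{2p}S\cap Z=\emptyset$. Let $L=L(m)$, with singular vector $v$, where for every $i$
\[
m_i(z)=\prod_{a\in S}\prod_{r=1}^py_1(z/aq^{2r-1})^e=\prod_{a\in S}\Big(q^p\frac{z-a}{z-q^{2p}a}\Big)^e .
\]
It lies in $\cC_\Sigma$ by (P4). If $b$ is not a pole of $m_j$, then by \eqref{comm} the part of $x_j^-$ at $b$ sends $v$ to singular vectors, hence to zero. So for every loop weight $m'\ne m$ of $L$, the quotient $m/m'$ is a product of $A$'s containing some $A_{j,b}$ with $b\notin Z$. Thus
\begin{equation}\label{far}
m/m'\ne n/n',\qquad m/m'\ne nn^*\qquad(m'\ne m).
\end{equation}
Put $W'=\bigoplus_n(L\ot W)_{mn}$. We show that $W'$ is singular and generates $L\ot W$.

Let $\Pi_t$ be the sum of the spectral projectors of $L_t\ot W$ for the loop weights $m(z/t)n(z)$. By the first part of \eqref{far}, these stay apart from all other loop weights, so $\Pi_t$ is continuous at $t=1$. Put $\iota_t(w)=\Pi_t(v\ot w)$. By (P2) the map $\iota_1$ is injective, and $\dim W'=\dim W$, so $\iota_1(W)=W'$.

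For generic $t$, formula \eqref{Fdef} gives $F_{L_t,W}\,\iota_t(w)=v\ot w$. Then \eqref{Drin} gives
\[
x_{i,r}^+\,\iota_t(w)=\iota_t\big(x_i^+[z^rm_i(z/t)]\,w\big).
\]
Let $t\to1$. The function $m_i$ is holomorphic near $S$ and vanishes there to order $e$, so the right side tends to zero. Hence $W'$ consists of singular vectors.

Suppose that $W'$ does not generate. Then there is a surjection of $L\ot W$ onto an irreducible $Q$ which kills $W'$. The corresponding map $L\to Q\ot W^*$ sends $v$ to a nonzero singular vector of loop weight $m$. Take the component of this vector with the greatest height in $Q$. By \eqref{lead} it is the product of the singular vector of $Q$ with a vector of $W^*$. By (P2), $m=m_Qn^*$ for some $n^*$, where $m_Q$ is the highest loop weight of $Q$.

On the other hand $m_Q=m'n$ is a loop weight of $L\ot W$. So $m/m'=nn^*$, and \eqref{far} forces $m'=m$. But then $(L\ot W)_{m_Q}\subset W'$ maps onto $Q_{m_Q}\neq0$, a contradiction.
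\end{proof}

\subsection{End of the proof}

Let $W$ be in $\cC_\Sigma$, and take $L$ from Lemma \ref{lemL}. For one of the two duals $L^\vee$, coevaluation embeds $W$ in $L^\vee\ot(L\ot W)$. The module $L^\vee$ is irreducible and lies in $\cC_\Sigma$ by (P4). Both factors are good by Lemma \ref{lemgood}(a). So $W$ is good by Lemma \ref{lemgood}(b).

This gives the isomorphisms $J_{V,W}$, which are natural by continuity. To obtain \eqref{cocycle}, apply \ref{appC2} to $V_t,V'_u,V''$ with generic $t,u$. First let $u\to1$ with $t$ fixed, and then let $t\to1$. The left side converges to the left side of \eqref{cocycle} because $V'$ and $V''$ are good and $J_{V_t,V'_u}=J_{V_{t/u},V'}$. On the right, $V_t$ stays separated from $V'_u\ot V''$ during the first limit, and $V'\ot V''$ is good.

Finally $\Phi$ preserves the trivial module, and $J$ is the identity when one factor is trivial. This completes the proof of Theorem \ref{thmJ}.

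\end{document}
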